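# Superlinear degree growth for proper maps between balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Angelo conjectured that a rational proper map $\mathbb B^n\to\mathbb B^N$ has degree at most $2N-3$ if $n=2$, and at most $(N-1)/(n-1)$ if $n\ge3$. We show that the conjecture is false in every source dimension, even for polynomial maps, and that no bound linear in $N$ holds. The maximal degree lies between $c_nN^{1+1/n}$ and $\frac12N^{1+1/(n-1)}$. For $n\ge3$ the upper bound replaces the known quadratic one. We also give an explicit polynomial proper map $\mathbb B^2\to\mathbb B^{13}$ of degree $24$.

## 1. Introduction

Let $\mathbb B^n$ be the unit ball in $\mathbb C^n$, and let $N\ge n\ge2$. The degree of a rational map $f=p/q$, written in lowest terms, is $\max(\deg p,\deg q)$. Forstnerič [Fo] proved that a proper holomorphic map $\mathbb B^n\to\mathbb B^N$ that is sufficiently smooth up to the boundary is rational, with degree bounded in terms of $n$ and $N$. A central problem of CR complexity theory is to determine
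$$D(n,N)=\max\{\deg f:\ f:\mathbb B^n\to\mathbb B^N\text{ rational and proper}\}.$$

**Degree conjecture** (D'Angelo; see [DKR], [DX, §8]). *One has $D(2,N)\le 2N-3$, and $D(n,N)\le\frac{N-1}{n-1}$ for $n\ge3$.*

### Previous results

The conjectured bounds hold and are sharp for monomial maps. This is due to D'Angelo, Kos and Riehl [DKR] for $n=2$, and to Lebl and Peters [LP1, LP2] for $n\ge3$. Monomial maps gave the best known lower bounds for $D(n,N)$.

For rational maps, the known cases of the conjecture include:

- $(n,N)=(2,3)$, by Faran [Fa];
- $(n,N)=(2,4)$, by Hu, Shi and Yuan [HSY];
- maps of geometric rank one with $n\ge3$, by Huang, Ji and Xu [HJX];
- $N=4n-6$ with $n\ge7$, by Ji and Yin [JY].

The best general upper bound was
$$D(n,N)\le\frac{N(N-1)}{2(2n-3)},$$
due to Meylan [Me] for $n=2$ and to D'Angelo and Lebl [DL] for all $n$.

### New results

**Theorem A.** *For every $k\ge2$ there is a polynomial proper map $\mathbb B^2\to\mathbb B^{k+5}$ of degree $3k$. Hence the degree conjecture fails for $n=2$ and every $N\ge13$.*

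The conjecture fails in every dimension, and it predicts the wrong order of growth. Following D'Angelo and Xiao [DX], let $\Gamma_f$ denote the Hermitian invariant group of $f$. It consists of the automorphisms $\gamma$ of the source such that $f\circ\gamma=\psi\circ f$ for some automorphism $\psi$ of the target.

**Theorem B.** *For every $n\ge2$ there is a constant $c_n>0$ with the following property. For every $N\ge n$ there is a polynomial proper map $f:\mathbb B^n\to\mathbb B^N$ such that*
$$\deg f\ge c_nN^{1+1/n}$$
*and $\Gamma_f$ contains an $(n-1)$-dimensional torus.*

The symmetry statement is optimal. If $\Gamma_f$ contains an $n$-torus, then $f$ is equivalent to a monomial map [DX, Theorem 5.1], and so it satisfies the conjectured linear bound.

Our last result shows that the exponent in Theorem B is close to the truth.

**Theorem C.** *Let $t$ be the least nonnegative integer with $\binom{t+n-1}{n-1}\ge N$. Then*
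$$D(n,N)\le\frac{tN}{n}<\frac12N^{1+1/(n-1)}.$$

For $n=2$ this is Meylan's bound. For $n\ge3$ it is, to my knowledge, the first general bound that is subquadratic in $N$. For $N\le\binom{n+1}2$ it gives $D(n,N)\le 2N/n$. In particular $D(n,\binom{n+1}2)\le n+1$, a bound that Al Helal [AH] proved for maps of geometric rank $n-1$.

Together, Theorems B and C give
$$c_n\,N^{1+\frac1n}\ \le\ D(n,N)\ \le\ \tfrac12\,N^{1+\frac1{n-1}}.$$
We do not determine the exact exponent.

### The idea of the construction

We first find polynomial identities
$$\|v\|^2=\sum_j|w_j(z,v)|^2\qquad(\|z\|=1)$$
in which the $w_j$ are linear in an auxiliary vector $v$. Such an identity remains true when $v$ is replaced by a polynomial function of $z$. We choose this function so that some of the outputs $w_j$ are fed back as inputs. The same small set of outputs then raises the degree once for each coordinate of $v$.

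Feedback of this kind is classical in scattering theory [Re]. We also use D'Angelo's partial tensor product operation [D], and the perturbation of positive definite Hermitian forms as in [DX, Lemma 6.1].

By the maximum principle, a nonconstant polynomial map that sends the unit sphere into the unit sphere is a proper map of balls. We use this without further comment. Sections 2, 3 and 4 are independent of one another.

## 2. An explicit counterexample

Fix $k\ge2$, and write $(z,w)$ for the coordinates of $\mathbb C^2$. For $(v_0,v_1,v_2)\in\mathbb C^3$ and $0\le j\le k+2$, put
$$u_j=\binom{k+2}{j}^{-1/2}\left[\binom kj z^{k-j}w^jv_0+\sqrt2\binom k{j-1}z^{k-j+1}w^{j-1}v_1+\binom k{j-2}z^{k-j+2}w^{j-2}v_2\right].$$
A summand is omitted if the lower index of its binomial coefficient lies outside $[0,k]$. Also put
$$A=zv_1-\sqrt2\,wv_0,\qquad B=\sqrt2\,zv_2-wv_1,$$
$$g=\sqrt{\frac{k}{k+2}}\left(zA,\ \frac{zB+wA}{\sqrt2},\ wB,\ \frac{zB-wA}{\sqrt{k+1}}\right).$$

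**Lemma 2.1.** *If $|z|^2+|w|^2=1$, then for all $v_0,v_1,v_2\in\mathbb C$,*
$$\sum_{j=0}^{k+2}|u_j|^2+\|g\|^2=|v_0|^2+|v_1|^2+|v_2|^2.\tag{1}$$

*Proof.* Give binary forms of degree $e$ in variables $s,t$ the standard $SU(2)$-invariant norm
$$\Big\|\sum_j a_js^{e-j}t^j\Big\|^2=\sum_j\binom ej^{-1}|a_j|^2.$$
Let $\ell=zs+wt$ and $v=v_0s^2+\sqrt2v_1st+v_2t^2$. Let $J=z\partial_t-w\partial_s$, so that $Jh$ is the Jacobian determinant of $(\ell,h)$. Then
$$Jv=\sqrt2(As+Bt),\qquad J^2v=\sqrt2(zB-wA).$$
Thus (1) says that
$$\|\ell^kv\|^2+\frac{k}{2(k+2)}\|\ell\,Jv\|^2+\frac{k}{2(k+1)(k+2)}|J^2v|^2=\|v\|^2.$$

Each summand is unchanged when one substitution from $SU(2)$ is applied to both $\ell$ and $v$. Since $\|\ell\|=1$, we may assume $\ell=s$. The three summands on the left then equal
$$|v_0|^2+\frac{2|v_1|^2}{k+2}+\frac{2|v_2|^2}{(k+1)(k+2)},\qquad \frac{k(|v_1|^2+|v_2|^2)}{k+2},\qquad\frac{2k|v_2|^2}{(k+1)(k+2)}.$$
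Their sum is $|v_0|^2+|v_1|^2+|v_2|^2$. ∎

**Proof of Theorem A.** We have
$$u_0=z^kv_0,\qquad u_1=\frac{kz^{k-1}wv_0+\sqrt2z^kv_1}{\sqrt{k+2}}.$$
Substitute
$$v_0=1,\qquad v_1=z^k,\qquad v_2=\frac{kz^{k-1}w+\sqrt2\,z^{2k}}{\sqrt{k+2}}.$$
Then $u_0=v_1$ and $u_1=v_2$, so these terms cancel from (1). Hence the polynomial map
$$f=(u_2,\dots,u_{k+2},\,g):\mathbb C^2\to\mathbb C^{k+5}$$
satisfies $\|f\|^2=1$ on the sphere.

Each $u_j$ has degree at most $3k$, and $g$ has degree at most $2k+2\le3k$. The component $u_{k+2}=w^kv_2$ has degree exactly $3k$. With $N=k+5$, the degree is $3N-15$, which exceeds $2N-3$ when $N\ge13$. ∎

## 3. Superlinear growth in every dimension

We prove the following more precise statement.

**Theorem 3.1.** *Let $n,m\ge2$, let $C_n=2n^2(6n)^n$, and let $\mu=(m+1,1,\dots,1)$. There is a polynomial proper map $f:\mathbb B^n\to\mathbb B^N$ with*
$$N\le C_nm^n,\qquad \deg f\ge m^{n+1}.$$
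*Each component of $f$ has the form $z^\alpha\psi(z^\mu)$, where $\alpha$ is a multi-index and $\psi$ is a polynomial in one variable.*

Multi-indices lie in $\mathbb N^n$, where $0\in\mathbb N$. We write $e_1=(1,0,\dots,0)$. Fix $n$ and $m$, and put
$$r=m^n,\qquad B=2nm,\qquad L=B+1.$$
Let $V$ be the $r$-dimensional space of complex polynomials $p(X_1,\dots,X_n)$ of degree less than $m$ in each variable.

A *term* is a function on $\mathbb C^n\times V$ of the form $z^\alpha\ell(p)$, where $\ell$ is a linear functional on $V$. The basic terms are
$$u_\alpha(z,p)=z^\alpha p(\alpha).$$
Let $u=(u_\alpha)_{|\alpha|<B}$. This vector has at most $L^n$ components. The symbol $\equiv$ denotes equality for all $z$ on the unit sphere and all $p\in V$.

### 3.1. Admissible spaces

A finite-dimensional space $W$ of functions on $\mathbb C^n\times V$ is *admissible* if it has a basis of terms $w_1,\dots,w_s$ with
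$$\sum_j|w_j|^2\equiv\|u\|^2.$$
The span of the components of $u$ is admissible.

**Lemma 3.2.** *Let $(w_j)$ be a basis of terms of a finite-dimensional space $W$. Let $(h_i)$ be finitely many terms in $W$, let $c_i\in\mathbb R$, and let $(g_l)$ be any finite family of terms, possibly empty. For all sufficiently small $\eta>0$, the space $W+\operatorname{span}(g_l)$ has a basis of terms $(w'_j)$ with*
$$\sum_j|w_j|^2-\eta\sum_ic_i|h_i|^2+\eta\sum_l|g_l|^2=\sum_j|w_j'|^2 .$$

*Proof.* Spaces spanned by terms split as direct sums according to the monomial $z^\alpha$. We may therefore treat one monomial at a time.

The first two sums are a Hermitian form in the $w_j$. It is positive definite for small $\eta$, so it is the sum of the squared moduli of another basis of $W$. The whole left side therefore equals $\|Q\phi\|^2$, where the column vector $\phi$ is a basis of $W+\operatorname{span}(g_l)$ and $Q$ is an injective constant matrix. Take $w'=(Q^*Q)^{1/2}\phi$. ∎

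This gives an **adjunction rule**. Suppose that $W$ is admissible and that
$$\sum_l|g_l|^2\equiv\sum_i c_i|h_i|^2,$$
where the $g_l$ are terms, the $h_i$ are terms in $W$, and the $c_i$ are real numbers of either sign. Then $W+\operatorname{span}(g_l)$ is admissible.

**Lemma 3.3.** *Let $W$ be admissible. Each of the following moves produces an admissible space.*

- **Move 1.** *For a term $h\in W$, adjoin $z_1h,\dots,z_nh$.*
- **Move 2.** *For a multi-index $\gamma$ such that $u_{\gamma+\alpha}\in W$ whenever $|\alpha|<B$, adjoin all $u_{\gamma+\alpha}$ with $|\alpha|=B$.*

*Move 1 raises the dimension by at most $n$, and Move 2 by at most $L^{n-1}$.*

*Proof.* For Move 1, apply the adjunction rule to $\sum_i|z_ih|^2\equiv|h|^2$.

For Move 2, write
$$x^\gamma(x_1+\dots+x_n-1)^B=\sum_{|\alpha|\le B}c_\alpha x^{\gamma+\alpha}.\tag{2}$$
The $c_\alpha$ are real, and $c_\alpha>0$ when $|\alpha|=B$.

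Fix $p\in V$. For real $X$, the function $|p(X)|^2$ is a polynomial $q(X)$ of total degree at most $2n(m-1)<B$. Apply the differential operator $q(x_1\partial_1,\dots,x_n\partial_n)$ to (2). Its order is less than $B$, so the result vanishes on the hyperplane $x_1+\dots+x_n=1$. The operator multiplies $x^{\gamma+\alpha}$ by $|p(\gamma+\alpha)|^2$. Setting $x_i=|z_i|^2$, we obtain
$$\sum_{|\alpha|=B}c_\alpha|u_{\gamma+\alpha}|^2\equiv-\sum_{|\alpha|<B}c_\alpha|u_{\gamma+\alpha}|^2.$$
The adjunction rule now applies. There are at most $L^{n-1}$ multi-indices with $|\alpha|=B$. ∎

Move 2 is the source of the gain. It carries all $m^n$ coordinates of $p$ one degree higher, at the cost of only $O(m^{n-1})$ new functions.

### 3.2. A nilpotent operator

For $0\le l<r$, write $l=\beta_1+\beta_2m+\dots+\beta_nm^{n-1}$ in base $m$, and put
$$\varphi_l(X)=\prod_{i=1}^n\binom{X_i}{\beta_i}.$$
These polynomials form a basis of $V$, and $\varphi_0=1$. Define a linear operator $T$ by
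$$(Tp)(X)=\sum_{j=1}^n\ \prod_{i<j}\binom{X_i}{m-1}\cdot\Big[p(0,\dots,0,X_j+1,X_{j+1},\dots,X_n)-p(0,\dots,0,X_j,\dots,X_n)\Big].\tag{3}$$

For $p=\varphi_l$, the $j$-th summand vanishes unless $\beta_1=\dots=\beta_{j-1}=0$ and $\beta_j\ge1$. In that case, by Pascal's rule, it is the basis element with digits
$$(m-1,\dots,m-1,\beta_j-1,\beta_{j+1},\dots,\beta_n).$$
Hence $T\varphi_0=0$, and $T\varphi_l=\varphi_{l-1}$ for $l\ge1$.

Let $(Sp)(X)=p(X+me_1)$. By Vandermonde's identity, $S\varphi_l-\varphi_l$ is a combination of the $\varphi_{l'}$ with $l'<l$. Therefore $M=TS$ satisfies
$$M^r=0,\qquad M^{r-1}\varphi_{r-1}=1.\tag{4}$$

**Lemma 3.4.** *There is an admissible space $W$ with $\dim W\le(2+n^22^n)L^n$ that contains all the components of $z^\mu u(z,Mp)$.*

*Proof.* Start with the span of the components of $u$. Apply Move 2 successively with $\gamma=0,e_1,2e_1,\dots,me_1$. After the move with $\gamma=ie_1$, the space contains $u_{ie_1+\beta}$ for all $|\beta|\le B$. In particular it contains $u_{(i+1)e_1+\alpha}$ for all $|\alpha|<B$, so the next move is allowed.

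We obtain an admissible space that contains $u_{me_1+\beta}$ for all $|\beta|\le B$. Its dimension is at most $L^n+(m+1)L^{n-1}\le2L^n$.

For $1\le j\le n$, let $\mathcal F_j$ be the family of terms $z^\lambda u_{me_1+\beta}$ such that

- $|\beta|\le B$;
- $\beta_i=0$ and $\lambda_i\le B$ for $i<j$;
- $\lambda_i\le1$ for $i\ge j$.

Each pair $(\beta_i,\lambda_i)$ takes at most $2L$ values, so $|\mathcal F_j|\le(2L)^n$. The members with $\lambda=0$ already lie in our space. Every other member is some $z_i$ times a member with smaller $|\lambda|$. Thus at most $n(2L)^n$ applications of Move 1 give an admissible space $W$ that contains every $\mathcal F_j$. It satisfies the stated dimension bound.

Now let $|\alpha|<B$. By (3), the term $z^{\mu+\alpha}(Mp)(\alpha)$ is a linear combination, with constant coefficients, of the terms $z^{\mu+\alpha}p(me_1+\beta)$ with
$$\beta=(0,\dots,0,\alpha_j+\sigma,\alpha_{j+1},\dots,\alpha_n),\qquad 1\le j\le n,\quad\sigma\in\{0,1\}.$$
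Such a term equals $z^\lambda u_{me_1+\beta}$, where
$$\lambda=(\alpha_1+1,\dots,\alpha_{j-1}+1,\,1-\sigma,\,1,\dots,1).$$
It therefore belongs to $\mathcal F_j$. ∎

### 3.3. Feedback

**Proof of Theorem 3.1.** Take $W$ from Lemma 3.4. The components of $z^\mu u(z,Mp)$ are terms in $W$. By Lemma 3.2 there are $\varepsilon>0$ and a vector $w$ of $\dim W$ terms such that
$$\|u(z,p)\|^2\equiv2\varepsilon^2\|z^\mu u(z,Mp)\|^2+\|w(z,p)\|^2.\tag{5}$$

Put $\varphi=\varphi_{r-1}$, and define a polynomial map $P:\mathbb C^n\to V$ by
$$P(z)=\sum_{i=0}^{r-1}(\varepsilon z^\mu)^iM^i\varphi .$$
By (4), we have $P(z)=\varphi+\varepsilon z^\mu MP(z)$. Set
$$a(z)=u(z,\varphi),\qquad b(z)=\varepsilon z^\mu u(z,MP(z)),\qquad \widetilde w(z)=w(z,P(z)).$$
Since $u$ is linear in $p$, we have $u(z,P(z))=a+b$. Substituting $p=P(z)$ in (5) gives
$$\|a+b\|^2=2\|b\|^2+\|\widetilde w\|^2\qquad\text{on the sphere.}$$
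By the parallelogram law,
$$\|a-b\|^2+\|\widetilde w\|^2=2\|a\|^2=\sum_{|\alpha|<B}2\varphi(\alpha)^2|z^\alpha|^2\qquad\text{on the sphere.}\tag{6}$$

Choose $K>2\max_{|\alpha|<B}\varphi(\alpha)^2$. Let $h$ be the monomial map with components
$$h_\alpha=\Big(K\frac{|\alpha|!}{\alpha!}-2\varphi(\alpha)^2\Big)^{1/2}z^\alpha,\qquad|\alpha|<B.$$
Then $\|h\|^2+2\|a\|^2=K\sum_{j<B}\|z\|^{2j}$, which equals $KB$ on the sphere. By (6), the polynomial map
$$f=(KB)^{-1/2}\,(h,\ a-b,\ \widetilde w)$$
sends the sphere into the sphere. Each of its components has the form $z^\alpha\psi(z^\mu)$. Since $L\le3nm$, the number of components is at most
$$(4+n^22^n)L^n\le 2n^2(6nm)^n=C_nm^n.$$

Finally, the component of $a-b$ with index $\alpha=0$ is the value at $X=0$ of $2\varphi-P(z)$. By (4), this is a polynomial in $z^\mu$ with leading term $-(\varepsilon z^\mu)^{r-1}$. Hence
$$\deg f\ge(r-1)|\mu|=(m^n-1)(m+n)\ge m^{n+1}.\qquad∎$$

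**Proof of Theorem B.** Suppose $N\ge2^nC_n$. Apply Theorem 3.1 with $m=\lfloor(N/C_n)^{1/n}\rfloor\ge2$, and append zero components to reach target dimension $N$. The degree is at least $2^{-n-1}(N/C_n)^{1+1/n}$.

The diagonal unitary maps $\tau=\operatorname{diag}(\tau_1,\dots,\tau_n)$ with $\tau_1^{m+1}\tau_2\cdots\tau_n=1$ form an $(n-1)$-torus. Composition with such a $\tau$ multiplies each component $z^\alpha\psi(z^\mu)$ by a unimodular constant. So this torus lies in $\Gamma_f$.

For the finitely many smaller values of $N$, use the linear embedding and decrease $c_n$. ∎

## 4. The upper bound

Let $f=p/q:\mathbb B^n\to\mathbb B^N$ be a rational proper map of degree $d$. Homogenize $(q,p)$ to a map $F:\mathbb C^{n+1}\to\mathbb C^{N+1}$ of degree $d$. Its components have no common factor, so $\{F=0\}$ has codimension at least two in $\mathbb P^n$.

On both spaces use the Hermitian form
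$$\langle x,y\rangle=-x_0\bar y_0+\sum_{j\ge1}x_j\bar y_j.$$
The polynomial $\|p\|^2-|q|^2$ vanishes on the sphere, so it is divisible by $\|z\|^2-1$. Homogenizing and polarizing gives the standard implication
$$\langle x,y\rangle=0\quad\Longrightarrow\quad\langle F(x),F(y)\rangle=0.\tag{7}$$

For a linear hyperplane $H\subset\mathbb C^{n+1}$, let
$$E(H)=\operatorname{span}F(H)\subset\mathbb C^{N+1}.$$
This is also the span of the coefficient vectors of $F|_H$. In the standard charts of the dual projective space $\check{\mathbb P}^n$, these vectors depend polynomially on $H$. Thus $\dim E(H)$ takes its maximal value $a$ on a dense Zariski open set $\Omega\subset\check{\mathbb P}^n$. By (7), $E(y^\perp)\subset F(y)^\perp$ for all $y\ne0$. Taking $y$ generic gives
$$a\le N.$$

The Plücker coordinates of $E(H)$ define a rational map $\check{\mathbb P}^n\dashrightarrow\mathbb P(\Lambda^a\mathbb C^{N+1})$. Represent it by a vector $\Pi$ of homogeneous polynomials with no common factor, and let $\delta=\deg\Pi$. The set $Z=\{\Pi=0\}$ has codimension at least two. We may assume that $\Omega\cap Z=\emptyset$.

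We will show that $d\le\delta\le at/n$. The first inequality uses the fact that the target form has only one negative direction. The second uses generic initial monomials and Macaulay's theorem. For earlier uses of these tools in the study of ball maps, see [GL] and [GN].

### 4.1. The first inequality

**Lemma 4.1.** $d\le\delta$.

*Proof.* Choose $y$ with $\langle y,y\rangle=-1$, $F(y)\ne0$ and $y^\perp\in\Omega$. A generic projective line through $[y]$ misses $\{F=0\}$. Parametrize such a line by
$$x(\zeta)=y+\zeta y',\qquad x(\infty)=y',$$
where $\langle y',y\rangle=0$ and $\langle y',y'\rangle=1$. The lines $\mathcal L_\zeta=\mathbb C\,F(x(\zeta))$ form a subbundle $\mathcal L$ of $\mathbb P^1\times\mathbb C^{N+1}$ of degree $-d$.

Write $\zeta^*=1/\bar\zeta$, and let $H_\zeta=x(\zeta^*)^\perp$. This hyperplane has the equation
$$\zeta\langle\,\cdot\,,y\rangle+\langle\,\cdot\,,y'\rangle=0.$$
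So the $H_\zeta$ form a pencil, $x(\zeta)\in H_\zeta$, and $H_\infty\in\Omega$.

The map $\zeta\mapsto E(H_\zeta)$, defined where $H_\zeta\in\Omega$, extends to a holomorphic map from $\mathbb P^1$ to the Grassmannian. Let $\mathcal E\subset\mathbb P^1\times\mathbb C^{N+1}$ be the corresponding subbundle. Its Plücker coordinates are obtained by restricting $\Pi$ to the pencil and removing common factors. Hence $\deg\mathcal E\ge-\delta$. By (7) and continuity,
$$\mathcal L_\zeta\subset\mathcal E_\zeta\subset(\mathcal L_{\zeta^*})^\perp\qquad\text{for all }\zeta\in\mathbb P^1.\tag{8}$$

Suppose that $d>\delta$. Then $\mathcal E/\mathcal L$ has positive degree. Vector bundles on $\mathbb P^1$ split into line bundles, so $\mathcal E/\mathcal L$ has a summand of positive degree. It therefore has a nonzero holomorphic section $s$ that vanishes at some point.

By (8), applied at $\zeta$ and at $\zeta^*$, the number $\langle s(\zeta),s(\zeta^*)\rangle$ does not depend on the lifts chosen in $\mathcal E$. It is a holomorphic function of $\zeta\in\mathbb P^1$ and it has a zero. So it vanishes identically.

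If $|\zeta|=1$, then $\zeta^*=\zeta$ and $\mathcal L_\zeta$ is a null line. Since the target form has signature $(N,1)$, the induced form on $\mathcal L_\zeta^\perp/\mathcal L_\zeta$ is positive definite. Thus $s$ vanishes on the unit circle, and hence everywhere. This is a contradiction. ∎

### 4.2. Reduction to monomials

Order the monomials in $x_0,\dots,x_{n-1}$ lexicographically, with $x_0>\dots>x_{n-1}$. A set $G$ of monomials of one degree is *strongly stable* if $x_i\nu/x_j\in G$ whenever $\nu\in G$, $x_j\mid\nu$ and $i<j$. For a set $T$ of monomials of one degree, put
$$T^+=\{x_i\nu:\ \nu\in T,\ 0\le i<n\}.$$
We use two classical theorems.

- **Galligo's theorem** [E, §15.9]. Let $U$ be a complex vector space of forms of one degree. After a generic linear change of variables, the set of leading monomials of the nonzero members of $U$ is strongly stable.
- **Macaulay's theorem** [Ma]. Among sets $T$ of monomials of a given degree and cardinality, $|T^+|$ is minimized by the set of lexicographically largest monomials.

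**Lemma 4.2.** *There is a strongly stable set $G$ of $a$ monomials of degree $d$ in $x_0,\dots,x_{n-1}$ such that*
$$\delta\le\sum_{\nu\in G}\deg_{x_{n-1}}\nu .$$

*Proof.* Fix $H_0\in\Omega$. Let $U$ be the span of the components of $F|_{H_0}$, so that $\dim U=a$. Choose linear coordinates on $\mathbb C^{n+1}$ such that $H_0=\{x_n=0\}$ and $x_0,\dots,x_{n-1}$ restrict to generic coordinates on $H_0$.

By Galligo's theorem, the set $G$ of the $a$ leading monomials of $U$ is strongly stable. Since $H_0\notin Z$ and $Z$ has codimension at least two, genericity also ensures that the pencil
$$H_c=\{x_n=cx_{n-1}\},\qquad c\in\mathbb P^1,$$
misses $Z$. Evaluating $\Pi$ at the linear form $x_n-cx_{n-1}$ therefore gives a polynomial vector $\Pi(c)$ that has degree exactly $\delta$ and has no zeros.

Let $V_\nu(c)\in E(H_c)$ be the coefficient of the monomial $\nu$ in $F(x_0,\dots,x_{n-1},cx_{n-1})$. Its degree in $c$ is at most $\deg_{x_{n-1}}\nu$.

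The vectors $V_\nu(0)$ with $\nu\in G$ are linearly independent. Indeed, take a basis of $U$ whose leading monomials are the members of $G$. The matrix of its coefficients at these monomials is triangular and invertible.

So $\omega(c)=\bigwedge_{\nu\in G}V_\nu(c)$ is not identically zero, and it spans $\Lambda^aE(H_c)$ for generic $c$. Hence $\omega=\lambda\Pi$ for a nonzero rational function $\lambda(c)$. As $\Pi(c)$ has no zeros, $\lambda$ is a polynomial. Therefore
$$\delta\le\deg\omega\le\sum_{\nu\in G}\deg_{x_{n-1}}\nu.\qquad∎$$

### 4.3. Counting

Let $b_j=\binom{j+n-1}{n-1}$ be the number of monomials of degree $j$ in $n$ variables, and put $b_{-1}=0$.

**Lemma 4.3.** *Let $T$ be a set of monomials of one degree, and let $j\ge0$. If $|T^+|\le b_j$, then*
$$|T|\le\frac{b_{j-1}}{b_j}\,|T^+|.$$

*Proof.* If $j=0$, then $T$ is empty, because $n\ge2$. Let $j\ge1$. After multiplying by a power of $x_0$, we may assume that the members of $T$ have degree $e\ge j$. By Macaulay's theorem, we may assume that $T$ consists of the lexicographically largest monomials of degree $e$.

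The $b_{j-1}$ largest monomials of degree $e$ are those divisible by $x_0^{e-j+1}$. Call this set $T_*$. Then $T_*^+$ consists of the $b_j$ monomials of degree $e+1$ divisible by $x_0^{e-j+1}$. If $T$ strictly contained $T_*$, then any $\nu\in T\setminus T_*$ would give a further element $x_1\nu$ of $T^+$. This would contradict $|T^+|\le b_j$.

So $T\subset T_*$. After dividing by $x_0^{e-j+1}$, we may assume that the members of $T$ have degree $j-1$.

For $\nu\in T$, give the pair $(\nu,x_i\nu)$ the weight $\deg_{x_i}(x_i\nu)$. The pairs with a given first entry have total weight $j+n-1$. The pairs with a given second entry have total weight at most $j$. Thus $(j+n-1)|T|\le j|T^+|$. This is the claim, since $b_{j-1}/b_j=j/(j+n-1)$. ∎

**Proof of Theorem C.** Take $G$ from Lemma 4.2, and put
$$T_j=\{\nu/x_{n-1}^j:\ \nu\in G,\ x_{n-1}^j\mid\nu\}.$$
Strong stability gives $T_{j+1}^+\subset T_j$. Also $|T_0|=a\le N\le b_t$. By Lemma 4.3 and induction,
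$$|T_j|\le a\,\frac{b_{t-j}}{b_t}\le b_{t-j}\qquad(0\le j\le t+1).$$
In particular $T_j$ is empty for $j>t$. Lemmas 4.1 and 4.2 now give
$$d\le\delta\le\sum_{j\ge1}|T_j|\le\frac a{b_t}\sum_{i=0}^{t-1}b_i=\frac a{b_t}\binom{t+n-1}{n}=\frac{at}{n}\le\frac{tN}{n}.$$

It remains to estimate $t$. We have $t\ge1$, because $N\ge2$. The arithmetic–geometric mean inequality gives $(n-1)!\le(n/2)^{n-1}$. By the minimality of $t$,
$$N>b_{t-1}\ge\frac{t^{n-1}}{(n-1)!}\ge\Big(\frac{2t}{n}\Big)^{n-1}.$$
Hence $t/n<\frac12N^{1/(n-1)}$. ∎

## References

[AH] A. Al Helal, *Degree of ball maps with maximum geometric rank*, arXiv:2410.14959.

[D] J. P. D'Angelo, *Several Complex Variables and the Geometry of Real Hypersurfaces*, CRC Press, 1993.

[DKR] J. P. D'Angelo, Š. Kos and E. Riehl, *A sharp bound for the degree of proper monomial mappings between balls*, J. Geom. Anal. 13 (2003), 581–593.

[DL] J. P. D'Angelo and J. Lebl, *On the complexity of proper holomorphic mappings between balls*, Complex Var. Elliptic Equ. 54 (2009), 187–204.

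[DX] J. P. D'Angelo and M. Xiao, *Symmetries in CR complexity theory*, arXiv:1703.09320.

[E] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.

[Fa] J. Faran, *Maps from the two-ball to the three-ball*, Invent. Math. 68 (1982), 441–475.

[Fo] F. Forstnerič, *Extending proper holomorphic mappings of positive codimension*, Invent. Math. 95 (1989), 31–62.

[GL] D. Grundmeier and J. Lebl, *Initial monomial invariants of holomorphic maps*, arXiv:1502.03434.

[GN] Y. Gao and S.-C. Ng, *A hyperplane restriction theorem for holomorphic mappings and its application for the gap conjecture*, arXiv:2110.07673.

[HJX] X. Huang, S. Ji and D. Xu, *A new gap phenomenon for proper holomorphic mappings from $B^n$ into $B^N$*, Math. Res. Lett. 13 (2006), 515–529.

[HSY] T. Hu, M. Shi and P. Yuan, *Sharp degree bound for rational proper maps from $\mathbb B^2$ to $\mathbb B^4$*, arXiv:2609.15698.

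[JY] S. Ji and W. Yin, *D'Angelo conjecture in the third gap interval*, Math. Z. 295 (2020).

[LP1] J. Lebl and H. Peters, *Polynomials constant on a hyperplane and CR maps of hyperquadrics*, Mosc. Math. J. 11 (2011), 285–315.

[LP2] J. Lebl and H. Peters, *Polynomials constant on a hyperplane and CR maps of spheres*, Illinois J. Math. 56 (2012), 155–175.

[Ma] F. S. Macaulay, *Some properties of enumeration in the theory of modular systems*, Proc. London Math. Soc. 26 (1927), 531–555.

[Me] F. Meylan, *Degree of a holomorphic map between unit balls from $\mathbb C^2$ to $\mathbb C^n$*, Proc. Amer. Math. Soc. 134 (2006), 1023–1030.

[Re] R. M. Redheffer, *On a certain linear fractional transformation*, J. Math. and Phys. 39 (1960), 269–286.
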